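\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\def\punkt{\refstepcounter{subsubsection}\medskip\noindent{\bf \thesubsubsection.\ }}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LG}{{}^{L}G}
\newcommand{\Bun}{\mathbf{Bun}}
\newcommand{\Higgs}{\mathbf{Higgs}}
\newcommand{\LHiggs}{{}^{L}\mathbf{Higgs}}
\newcommand{\Loc}{{}^{L}\mathbf{Loc}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
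\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Rep}{\op{Rep}}
\newcommand{\QCoh}{\op{QCoh}}
\newcommand{\Perf}{\op{Perf}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Dol}{\op{Dol}}
\newcommand{\ul}{\underline}

\begin{document}

\title{Langlands duality for $z$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

We prove that the geometric Langlands correspondence degenerates to the Fourier--Mukai duality of Hitchin systems.

Each side of the correspondence moves in a family over the affine line. Flat $\LG$-connections on a curve become Higgs bundles through Deligne's $z$-connections. The $\mathcal D$-modules on the stack of $G$-bundles become sheaves on its cotangent stack through the Rees construction. Donagi and Pantev \cite[Section~2]{dp} predicted that the correspondence itself moves in this family, with Hecke operators given by Saito's Hodge filtration. We construct such a family of functors on perfect complexes, for every semisimple group and every curve of genus at least two, over the whole Hitchin base. The result has four parts.

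\begin{itemize}
\item The Hecke operators act on Rees modules. On the Rees modules that come from Hodge theory, they generate an action of sheaves on the stack of \emph{semistable} $z$-connections.
\item Acting on the Whittaker sheaf, with its Hodge filtration, gives a fully faithful functor from perfect complexes on that stack to Rees modules.
\item At $z=1$ this functor is the geometric Langlands correspondence.
\item At $z=0$ it is a fully faithful functor between the two Hitchin systems. It is an equivalence over the elliptic locus, and on smooth Hitchin fibers it induces the duality of \cite{dp}.
\end{itemize}

For a torus, the family is the Fourier--Mukai transform for Rees modules on an abelian variety; see \cite{schnell}. For other groups the two ends have been studied separately. The equivalence at $z=1$ is the theorem of Gaitsgory, Raskin and their collaborators \cite{glc}, which we use as an input.

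At $z=0$, the duality away from the discriminant is the main theorem of \cite{dp}; an algebraic proof is in \cite{cz}. In type $\mathsf A$ it was extended to integral spectral curves by Arinkin \cite{arinkin2}, and to fine compactified Jacobians of reduced curves in \cite{mrv}. Arinkin and Fedorov \cite{af} constructed a partial transform for general groups. P\u{a}durariu and Toda \cite{pt} formulated a conjecture over the whole base, with semistable Higgs bundles on the spectral side. Toda \cite{toda1,toda2} proved it for $\op{GL}_2$ over reduced spectral curves, and in type $\mathsf A$ over an open set strictly larger than the elliptic locus. A local version is studied in \cite{dfp}.

The closest work on the passage between the two ends is Arinkin's thesis \cite{arinkin1}, which is formal in $z$ and concerns smooth fibers, and the work of Frenkel and Teleman \cite{ft} near the locus of opers. We know of no earlier construction of the family for a non-abelian group.

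\subsection{Outline}

Let $G$ be a connected complex semisimple group and $C$ a smooth projective connected curve of genus $g\ge2$. Let $\Bun$ be the stack of $G$-bundles, and let $\sD(\Bun)$ be the derived category of graded modules over the Rees algebra of differential operators. Let $\cH\to\mathbb A^1$ be the stack of semistable $z$-connections for $\LG$. Its fiber at $z=1$ is the stack $\Loc$ of local systems. Its fiber at $z=0$ is the stack $\LHiggs$ of semistable Higgs bundles. Precise conventions are in section~\ref{ss:notation}.

\subsubsection{The spectral decomposition}

The Hecke functors at all points of $C$ combine into an action $E\star N$ of a tensor category $\cT$ on $\sD(\Bun)$. The universal $z$-connection gives a tensor functor $\cT\to\QCoh(\cH)$. A complex of Rees modules is \emph{of Hodge type} if its cohomology sheaves are built by extensions from pure Hodge modules.

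\begin{thm}\label{thm:A}
The complexes of Hodge type lie in a full subcategory of $\sD(\Bun)$ which is stable under colimits and under $\cT$, and on which $\cT$ acts through $\QCoh(\cH)$. Perfect complexes on $\cH$ preserve the coherent objects of this subcategory.
\end{thm}

The proof is in section~\ref{s:spectral}. We present $\QCoh(\cH)$ as a quotient of $\cT$ by explicit relations. These hold at $z=1$, and Hodge theory carries them to $z=0$.

\subsubsection{The duality}

The Whittaker sheaf has a natural lift to mixed Hodge modules. Let $\cW$ be its Rees complex.

\begin{thm}\label{thm:B}
The functor
\[
\Phi:\Perf(\cH)\longrightarrow\sD(\Bun),\qquad E\longmapsto E\star\cW,
\]
is fully faithful, has coherent values, and intertwines tensorization functors with Hecke functors. It is therefore an equivalence onto the thick subcategory generated by the Hecke translates of $\cW$. At $z=1$ it is, up to a shift, the restriction to $\Perf(\Loc)$ of the inverse of the geometric Langlands equivalence.
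\end{thm}

This is proved in section~\ref{s:duality}. We test full faithfulness on families of extensions of variations of Hodge structure. The proof needs a formula for morphisms out of $\cW$, which is established in section~\ref{s:whittaker}.

\subsubsection{The classical limit}

Put $\Higgs=T^*\Bun$. Let $B$ be the common Hitchin base and $\Delta\subset B$ the discriminant. Let $B^{\rm ell}$ be the largest open subset over which all Higgs bundles for $G$ and for $\LG$ are stable. It contains $B-\Delta$ and the anisotropic locus of \cite{ngo}.

\begin{thm}\label{thm:C}
Let $\Phi_0:\Perf(\LHiggs)\to D_{\rm coh}(\Higgs)$ be the specialization of $\Phi$ at $z=0$.
\begin{enumerate}
\item[{\bf (1)}] $\Phi_0$ is fully faithful and intertwines tensorization with the classical limit Hecke functors. It sends a complex supported over a closed subset of $B$ to a complex supported over the same subset.
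\item[{\bf (2)}] Over $B^{\rm ell}$ it induces an equivalence of bounded derived categories of coherent sheaves.
\item[{\bf (3)}] Let $p$ be a $G$-Higgs bundle over $b\in B-\Delta$, and let $\mathfrak L_p$ be the line bundle on the dual fiber attached to $p$ in \cite{dp}. Then $\Phi_0(\mathfrak L_p)$ has support $\{p\}$.
\end{enumerate}
\end{thm}

Here the signs in the identification of the bases and in the duality of \cite{dp} are chosen to match the convention for Hecke modifications. The proof is in section~\ref{s:limit}.

\subsection{Open problems and loose ends}

We treat perfect complexes, which at $z=1$ generate the tempered part of the correspondence. We do not extend $\Phi$ to coherent sheaves with nilpotent singular support, and we do not compare the image of $\Phi_0$ with the limit category of \cite{pt}. Our argument starts from the theorem at $z=1$. An argument in the opposite direction would give a new proof of that theorem, and might apply to ramified cases.

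\subsection{Review and notation}\label{ss:notation}

\punkt Write $K$ for the canonical bundle of $C$. We fix a square root of $K$, a point $x_0\in C$, and a faithful representation $V$ of $\LG$ of dimension $n$. Since $\mathfrak g^*/\!/G={}^L\mathfrak g/\!/\LG$, the Hitchin maps $h$ and ${}^Lh$ have the same base $B$. Its dimension is $d=\dim\Bun$. The Hitchin section is $\sigma:B\to\Higgs$. Categories are stable $\infty$-categories and functors are derived. \emph{Connective} means concentrated in cohomological degrees $\le0$.

\punkt\label{p:moduli} A $z$-connection on an $\LG$-bundle $E$ is semistable if $z\ne0$, or if $z=0$ and the Higgs bundle $V_E$ is semistable. All associated bundles are then semistable of degree zero, so their horizontal sections vanish nowhere or everywhere. We use the following facts \cite{simpson2,simpson3,faltings,bd}. The stack $\cH$ is of finite type. The stack $\LHiggs$ is reduced and flat over $B$, and its closed points are the polystable Higgs bundles. It has a good moduli space which is projective over $B$ and has a $\Gm$-equivariant quasi-finite map to a projective space.

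\punkt All objects are graded, with $z$ of degree one. We call this grading the \emph{$z$-degree} and allow rational values. This only replaces each category by a sum of copies of itself indexed by $\mathbb Q/\mathbb Z$. On $\cH$ the grading comes from rescaling the $z$-connection. The coordinates on $B$ have positive degree.

For a smooth variety $X$, let $\sD(X)$ be the derived category of graded quasi-coherent modules over $\bigoplus_pF_p\mathcal D_X\,z^p$. For smooth stacks it is defined by descent. An object $N$ specializes to a complex of $\mathcal D$-modules $N_1=N/(z-1)$ and to a complex $N_0=N/z$ on $T^*X$. It is \emph{coherent} if it has bounded coherent cohomology on every quasi-compact open set.

We write $\Hom$ for the graded complex of $\CC[z]$-modules of morphisms. For coherent objects on a quasi-compact stack, $\Hom$ commutes with both specializations, and each of its cohomology groups is bounded below in $z$-degree. So the graded Nakayama lemma applies.

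\punkt Let $\sM(X)$ be the category whose objects consist of $N,\overline N\in\sD(X)$, an ind-constructible complex $F$, and identifications of $N_1$ and $\overline N_1$ with the $\mathcal D$-modules attached to $F$ and to its complex conjugate. A complex of real mixed Hodge modules gives such an object.

By a \emph{pure Hodge module} we mean a finite sum of direct summands, in $\sM(X)$, of polarizable real Hodge modules. We allow the Hodge types to be shifted by $(a,b)\in\mathbb Q^2$, which adds $a+b$ to the weight. This includes half Tate twists and polarizable complex variations of Hodge structure. A bounded complex is \emph{pure of weight $w$} if its $i$-th cohomology is pure of weight $w+i$.

We use these results of Saito \cite{saito1,saito2}. The Rees module $N$ of a pure Hodge module has no $z$-torsion, and $N_0$ is Cohen--Macaulay of dimension $\dim X$. Projective direct images preserve pure complexes and their weights. Pure modules of a fixed weight are stable under kernels and cokernels, and have no nonzero morphisms to pure modules of smaller weight.

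A Rees module is \emph{of Hodge type} if, on each quasi-compact open set, it is a finite successive extension of Rees modules of pure Hodge modules. A coherent complex is of Hodge type if its cohomology sheaves are. The next lemma is Deligne's weight argument \cite{deligne}.

\begin{lem}\label{lem:weights}
Suppose an object of $\sM(X)$ has a finite increasing filtration whose $k$-th graded piece is pure of weight $k$. Then its cohomology sheaves are of Hodge type. So are all modules obtained from such sheaves by repeatedly taking kernels, images and cokernels of maps induced by filtered morphisms.
\end{lem}
\pf In the spectral sequence of the filtration, $d_1$ joins pure modules of equal weight, so $E_2$ is pure. The later differentials lower the weight and vanish. Hence each cohomology sheaf has a filtration whose $w$-th graded piece is pure of weight $w$. Such filtered modules form an abelian category, in which morphisms are strict for all the filtrations \cite[5.1.14]{saito1}. \epf

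\punkt\label{p:hecke} Let $\cT$ be the presentable tensor category over $\sD({\rm pt})$ which is universal for having a tensor functor
\[
\Rep(\LG)\to\cT\otimes\sD(C),\qquad V'\mapsto\ul{V'}.
\]
Its action on $\sD(\Bun)$ is constructed in the Appendix. For a line bundle $L$ on $C$, the coherent cohomology $R\Gamma(C,\ul{V'}\otimes L)$ is a dualizable object of $\cT$.

For a smooth projective variety $S$, let $p_*$ be de Rham homology along $S$, the left adjoint of pullback. Suppose we are given a map $S\to C^I$, a finite dimensional representation $V'$ of $(\LG)^I$, and a polarizable variation $\VV'$ of weight zero on $S$. We call $p_*(\ul{V'}|_S\otimes\VV')\in\cT$ a \emph{Hecke object}. Its image in $\QCoh(\cH)$ is perfect. By Proposition~\ref{prop:hecke}, its action lifts to $\sM(\Bun)$ and preserves pure complexes and their weights.

\punkt We use three theorems at $z=1$. The square root of $K$ identifies the half-twisted $\mathcal D$-modules of \cite{glc} with ordinary ones.
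\begin{itemize}
\item[(L1)] The Hecke action on $\mathcal D$-modules on $\Bun$ factors through $\QCoh(\Loc)$. This is due to Drinfeld and Gaitsgory \cite[Corollary~4.5.5]{outline}.
\item[(L2)] Acting on the vacuum Poincar\'e object is a fully faithful functor on $\Perf(\Loc)$. It is the restriction of the inverse Langlands equivalence \cite{glc}.
\item[(L3)] Suppose $E\in\QCoh(\Loc)$ is supported on the local systems with one fixed semisimplification. Then for any $N$, all coherent submodules of the cohomology sheaves of $E\star N$ have nilpotent singular support \cite[Section~14.5]{agkrrv}.
\end{itemize}

\section{Spectral decomposition for Rees modules}\label{s:spectral}

This section proves Theorem~\ref{thm:A}. The relations we use are modeled on the averaging functors of \cite{fgv}.

We use one general fact twice. Suppose finitely many perfect complexes on a finite type quotient stack $Y$ act by zero on a $\QCoh(Y)$-module. Then the action factors through the open complement of their supports. Indeed, an object of $\QCoh(Y)$ is killed by them exactly when it is a direct image from that complement, as one checks on affine charts.

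\subsection{A Tannakian presentation}

Fix a finite map $\pi:C\to\mathbb P^1$. Choose $k$ so large that $L=\pi^*\cO(k)$ has degree greater than $n(2g-2)$ and $H^1(C,V_E\otimes L)=0$ at all points of $\cH$. Put
\[
\Gamma=R\Gamma(C,\ul V\otimes\pi^*\cO(k)),\qquad\Gamma'=R\Gamma(C,\ul V\otimes\pi^*\cO(k+1)).
\]
Let $\cH'\supset\cH$ be the stack of all $z$-connections with $H^1(C,V_E\otimes L)=0$. On $\cH'$ these two objects become vector bundles, say of ranks $r$ and $r'$.

\begin{lem}\label{lem:tannaka}
$\QCoh(\cH')$ is the quotient of $\cT$ by the ideal generated by $\wedge^{r+1}\Gamma$ and $\wedge^{r'+1}\Gamma'$. The category $\Perf(\cH')$ is generated, as a thick subcategory, by grading shifts of tensor products of objects $R\Gamma(C,\ul{V'}\otimes L')$ with $L'$ a line bundle.
\end{lem}
\pf A tensor functor from the quotient to a tensor category $\sK$ is a tensor functor $\Rep(\LG)\to\sK\otimes\sD(C)$ for which the two exterior powers vanish. We classify these in four stages.

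We use Iwanari's theorem \cite[Section~3]{iwanari}: tensor functors out of $\Rep(\op{GL}_s)$ are the same as objects with $\wedge^{s+1}=0$ and $\wedge^s$ invertible. A dualizable object $\Gamma$ with $\wedge^{r+1}\Gamma=0$ is of this kind once we split $\sK$ according to the categorical dimension $s\in\{0,\dots,r\}$ of $\Gamma$. Indeed, $\wedge^j\Gamma$ is a retract of $\wedge^{j+1}\Gamma\otimes\Gamma^\vee$ for $j\ne s$, so $\wedge^{s+1}\Gamma=0$. Then $\wedge^s\Gamma$ has dimension one and exterior square zero, and is therefore invertible.

{\bf (i)} Put $F=\pi_*\ul V\in\sK\otimes\QCoh(\mathbb P^1)$. By Beilinson's resolution, to give $F$ is to give a pencil $\Gamma\otimes\cO(-1)\to\Gamma'\otimes\cO$, whose cone is $F(k+1)$. So $F$ is classified by a tensor functor from $\QCoh$ of a stack of pencils. This stack is a finite union of quotients of vector spaces by products of general linear groups.

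After pullback to the Galois closure of $\pi$, the object $F$ is filtered by line bundle twists of pullbacks of $\ul V$. Hence some exterior power of $F$ vanishes. No exterior power of the universal cone vanishes at a point where the pencil is not injective. So the functor factors through the open substack on which the cone is a vector bundle.

For the remaining stages, consider the left adjoints of pullback from $\sK$. For $\sK\otimes\QCoh(Y)$, with $Y=\mathbb P^1$ or $C$, the adjoint is $R\Gamma(Y,-\otimes\omega_Y)[1]$. For $\sK\otimes\sD(C)$ it is $p_*$. These adjoints commute with change of $\sK$, and preserve connective objects when $\sK$ is $\QCoh$ of a stack. Thus sections of a vector bundle in a universal family are classified, for every $\sK$, by a \emph{connective} free commutative algebra. Colimits of connective commutative algebras are connective.

{\bf (ii)} The object $\ul V$ on $C$ is recovered from an algebra map $\pi_*\cO_C\to\op{End}(F)$. Resolve $\pi_*\cO_C$ by free associative algebras on vector bundles. This shows that such maps are classified by a connective algebra. The universal module is a vector bundle on $C$, since its direct image is one. We keep the components on which it has rank $n$.

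{\bf (iii)} On a curve, the Rees algebra is freely generated by the operators of order $\le1$, subject to identifying the units. So a lift of $\ul V$ to $\sK\otimes\sD(C)$ is a $z$-splitting of its Atiyah sequence. Splittings are classified by a filtered algebra whose associated graded classifies sections of $\op{End}(\ul V)\otimes K$. It is connective.

{\bf (iv)} By Iwanari's theorem $\ul V$ now defines a tensor functor on $\Rep(\op{GL}_n)$. An extension to $\Rep(\LG)$ is an algebra map from the image of $\cO(\op{GL}_n/\LG)$ to the unit. Resolving by free commutative algebras, we again get a connective classifying algebra.

So the quotient is $\QCoh$ of a derived stack which is affine over an open substack of the stack of pencils. By construction this stack is $\cH'$. It is quasi-affine over $\mathbb A^1\times B\op{GL}_r\times B\op{GL}_{r'}$. Hence tensor products of $\Gamma$, $\Gamma'$ and their duals generate $\Perf(\cH')$. By Serre duality the duals are shifts of objects of the stated form. \epf

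\subsection{A vanishing theorem}

\begin{lem}\label{lem:strict}
Let $N$ be a pure Hodge module on $\Bun$, and let $\deg L>n(2g-2)$. For every $m$, the cohomology sheaves of $R\Gamma(C,\ul V\otimes L)^{\otimes m}\star N$ have no $z$-torsion.
\end{lem}
\pf The complex $\ul V^{\boxtimes m}\star N$ on $\Bun\times C^m$ is pure. Let $N'$ be one of its cohomology sheaves, pulled back to $Y\times C^m$ for an affine chart $Y$. It suffices to prove
\begin{equation}\label{eq:van}
H^i(Y\times C^m,N'_0\otimes L^{\boxtimes m})=0\qquad(i>0).
\end{equation}
By induction on the $z$-degree the same vanishing then holds for $N'$. The cohomology sheaves in the lemma are then the underived direct images of the torsion-free sheaves $N'\otimes L^{\boxtimes m}$.

Let $\xi_1,\dots,\xi_m$ be the components of the Higgs field of $N'_0$ along $C^m$. Place Koszul complexes in degrees $\le0$. Consider the Koszul complex of $(\xi_j)$ with last term $N'_0\otimes\boxtimes_j(K\otimes L_j)$, where the $L_j$ are ample. It has no hypercohomology in positive degrees. For the full graded de Rham complex on $Y\times C^m$ this is Saito's vanishing theorem \cite[2.33]{saito2}, in the relative form obtained by compactifying $Y$ and twisting by a sufficiently ample bundle. The directions along $Y$ are then removed by graded Nakayama.

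The Koszul complex of $(\xi_j^n)$ with last term $N'_0\otimes L^{\boxtimes m}$ is filtered by complexes of this kind, with $L_j=L\otimes K^{-e_j}$ and $1\le e_j\le n$. So it too has no hypercohomology in positive degrees.

Since $\wedge^{n+1}\ul V=0$, the Higgs field of $\ul V$ at $z=0$ satisfies a Cayley--Hamilton equation $\chi(\xi)=\xi^n+c_1\xi^{n-1}+\dots+c_n=0$. Here $c_i\in\op{End}(1)\otimes R\Gamma(C,K^i)$, where $1$ is the unit of $\cT$ at $z=0$. The $H^1$-component of $c_i$ vanishes locally on $C$, so it acts by zero on cohomology sheaves. The coefficients of the $H^0$-components define a graded polynomial ring $A$, with generators of positive $z$-degree, which acts on $N'_0$. For this action $\chi(\xi_j)=0$ for every $j$.

The Koszul complex of $(\chi(\xi_j))$ therefore has zero differential, and $N'_0\otimes L^{\boxtimes m}$ is a direct summand of it. After applying $-\otimes_A\CC$ it agrees with the Koszul complex of $(\xi_j^n)$. By graded Nakayama it has no hypercohomology in positive degrees. This proves \eqref{eq:van}. \epf

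\subsection{Proof of the spectral decomposition}

We show that the relations defining $\QCoh(\cH)$ kill every $N$ of Hodge type. By extensions and Proposition~\ref{prop:hecke}(d), we may assume that $N$ is pure.

By Lemma~\ref{lem:strict}, $\wedge^{r+1}\Gamma\star N$ has torsion-free cohomology. By (L1) it vanishes at $z=1$. So it vanishes, and likewise for $\Gamma'$. By Lemma~\ref{lem:tannaka}, $N$ lies in a subcategory on which $\QCoh(\cH')$ acts. By the same lemma and Proposition~\ref{prop:hecke}(c), perfect complexes preserve coherence there.

It remains to remove the unstable locus $\cH'-\cH$, which lies in $z=0$. Choose a ramified double cover $C'\to C$, with structure sheaf $\cO\oplus\delta^{-1}$. For a representation $V'$, let $J(V')$ be the anti-invariant part of the Hecke object $p_*(\ul{V'}|_{C'})$. The map $\pi_1(C')\to\pi_1(C)$ is onto, so on $\Loc$ the complex $J(V')$ is a vector bundle placed in odd degree. Choose $m$ larger than its rank. Then $\Sym^mJ(V')\star N$ vanishes at $z=1$. It is a summand of a pure complex, so it vanishes.

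The support of $\Sym^mJ(V')$ contains every Higgs bundle for which $V'_E\otimes\delta^{-1}$ has a nonzero section killed by the Higgs field, because $J(V')$ has even cohomology there. Every unstable nilpotent Higgs bundle, over any algebraically closed field, has this property for some $V'$. To see this, take a Higgs subbundle $Q\subset V_E$ of positive degree and rank $s$. The Higgs field kills $\det Q\subset\wedge^sV_E$, and $(\det Q)^j\otimes\delta^{-1}$ has a section for large $j$. So $V'=(\wedge^sV)^{\otimes j}$ works. Finitely many of these supports therefore cover the unstable nilpotent locus. Hence every perfect complex supported on that locus kills $N$.

Finally, let $E$ be a perfect complex with support $\cH'-\cH$. Take successive cones on $z$ and on the homogeneous coordinates of $B$. The result is supported on the unstable nilpotent locus, so it kills $N$. Since $E\star N$ is coherent, graded Nakayama gives $E\star N=0$. The objects of $\sD(\Bun)$ killed by $E$ and by the two exterior powers form the subcategory required in Theorem~\ref{thm:A}. \epf

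\section{Duality for $z$-connections}\label{s:duality}

This section proves Theorem~\ref{thm:B}. Let $\cC\subset\sD(\Bun)$ be the thick subcategory generated by the objects $E\star N$, with $E\in\Perf(\cH)$ and $N$ of Hodge type.

\subsection{The Whittaker sheaf}\label{ss:W}

Let $P_0\subset G$ be a Borel subgroup, with torus $T$ and simple roots $\alpha_1,\dots,\alpha_\ell$. Put $\theta=(2g-2)\rho^\vee$. For a dominant rational coweight $\nu$, let $X_\nu\subset\Bun$ be the quasi-compact open substack of bundles of Harder--Narasimhan type $\le\theta+\nu$.

The $P_0$-bundles whose $T$-bundle is isomorphic to $(2\rho^\vee)(K^{1/2})$ form a smooth closed substack $i:\Sigma\to X_0$. Their extension classes along the simple roots lie in $H^1(C,K)=\CC$ and give a smooth map $\Sigma\to\mathbb A^\ell/T$. Let $k:\Sigma^\circ\to\Sigma$ be the preimage of the open orbit $BZ(G)$. Let $\mathcal R$ be the local system on $\Sigma^\circ$ given by the regular representation of $Z(G)$. With $j:X_0\to\Bun$ the inclusion, put
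\[
\cW=j_!\,i_*\,k_*\mathcal R.
\]
We form this in mixed Hodge modules on stacks \cite{tubach}, shift it so that it is a module on $X_0$, and use the same letter for its Rees complex.

Up to shift, $\cW_1$ is the vacuum Poincar\'e object of \cite{glc}. Indeed, the $!$-direct image of the exponential $\mathcal D$-module along $\mathbb A^\ell\to\mathbb A^\ell/T$ is the Fourier transform of the $!$-extension of $\mathcal R$ from the open orbit, which is the $*$-extension.

Put $c(N)=\Hom_{X_0}(\cW,N)$. The following proposition is proved in section~\ref{s:whittaker}. It is a filtered form of the relation between Whittaker coefficients and the Hitchin section found in \cite{fr}.

\begin{prop}\label{prop:W}
For $N\in\cC$, restriction gives an isomorphism $\Hom(\cW,N)\cong c(N)$. If $N\in\cC$, or if $N$ is of Hodge type on $X_0$, then
\[
c(N)_0\cong R\Gamma(B,\sigma^*N_0)[-d],
\]
up to a shift of $z$-degree on each $Z(G)$-isotypic part.
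\end{prop}

\begin{cor}\label{cor:W}
Let $N$ be a module of Hodge type on $X_0$. Then $c(N)$ lies in cohomological degrees $[0,d]$. If $N_1$ has nilpotent singular support, then $c(N)$ is a finite free $\CC[z]$-module in degree $d$.
\end{cor}
\pf The Hitchin section has codimension $d$ in the smooth locus of $\Higgs$. So $\sigma^*N_0$ lies in degrees $[-d,0]$. The section meets the nilpotent cone in a single point. In the nilpotent case its $d$ local equations therefore form a regular sequence on the Cohen--Macaulay sheaf $N_0$, and $\sigma^*N_0$ is a module of finite length. Now apply graded Nakayama. \epf

\subsection{Strategy of the proof}

For $N\in\cC$, define $\Psi(N)\in\QCoh(\cH)$ by
\[
R\Gamma(\cH,E\otimes\Psi(N))=\Hom(\cW,E\star N),\qquad E\in\Perf(\cH).
\]
As in \cite{glc}, $\cA=\Psi(\cW)$ is an associative algebra, namely the internal endomorphism algebra of $\cW$ in $\op{Ind}\cC$. The functor $\Phi$ is fully faithful exactly when the cone $\cQ$ of the unit $\cO\to\cA$ vanishes. We know two things about $\cQ$.
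\begin{itemize}
\item[(Q1)] $\cQ[z^{-1}]=0$. This follows from (L2) and Proposition~\ref{prop:W}, because $\cW_1$ is extended by zero from $X_0$.
\item[(Q2)] For a graded perfect complex $E$ on $\LHiggs$, each cohomology group of $R\Gamma(E\otimes\cQ_0)$ is bounded below in $z$-degree and has finite dimensional graded pieces. For $\cA$ this follows from Proposition~\ref{prop:W}, and for $\cO$ from \ref{p:moduli}.
\end{itemize}
We first show that $\cQ$ vanishes on certain families through the fixed points of $\Gm$. We then use (Q2) to show that these families detect $\cQ$.

\subsection{Families of extensions}

Let $y\in\LHiggs$ be polystable, with $ty\cong y$ for all $t\in\Gm$. The pairs $(t,\,ty\cong y)$ form an extension of $\Gm$ by the reductive group $\op{Aut}(y)$. Fix a rational cocharacter of this extension which lifts the identity of $\Gm$ and is central in the identity component. It makes $y$ a system of Hodge bundles.

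Let $\lambda$ be a cocharacter of $\op{Aut}(y)$. It defines a parabolic subgroup $P=MU\subset\LG$ and a graded reduction of $y$ to the Levi subgroup $M$. The Higgs bundles associated with this reduction are summands of those associated with $y$, so they are polystable of degree zero. By Simpson's correspondence \cite{simpson1}, the reduction is the associated graded of a tensor functor $\VV$ from $\Rep(M)$ to polarizable variations of Hodge structure of weight zero. The Rees construction makes $\VV$ a family of $z$-connections for $M$.

Let $S_\lambda\to\mathbb A^1$ be the derived stack classifying a $z$-connection for $P$, an identification of its $M$-quotient with $\VV$, and a reduction to $M$ of its fiber at $x_0$. Induction gives a map $s:S_\lambda\to\cH$. For $\lambda=0$ it is a section $\mathbb A^1\to\cH$ through $y$. The cocharacter $\lambda$ acts on $\VV$, and hence acts on $S_\lambda$ over $\cH$.

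\begin{lem}\label{lem:S}
{\bf (a)} $S_\lambda$ is affine. For one choice of sign, its ring of functions has non-negative $\lambda$-weights, and its weight zero part is $\CC[z]$.

{\bf (b)} $\Pi=s_*\cO$ is the colimit of a diagram of sums of Hecke objects. The action of this diagram lifts to $\sM(\Bun)$.
\end{lem}
\pf {\bf (a)} Filter $U$ by $\lambda$-weights, with vector group quotients $\mathfrak u_j$. Let $D_j$ be the de Rham cohomology of $(\mathfrak u_j)_\VV$ relative to $x_0$. A horizontal section vanishing at $x_0$ is zero. So $D_j$ is perfect over $\CC[z]$, of amplitude $[1,2]$. Lifting the connection through the $j$-th step adjoins the generators $D_j^\vee[-1]$ to the ring of functions. These are connective, and their $\lambda$-weights are nonzero and all of one sign.

{\bf (b)} This is a form of Beilinson's spectral projector; compare \cite{agkrrv}, and \cite{faergeman} for its use in making eigensheaves motivic.

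Twist the algebra $\cO(\LG/U)\in\Rep(\LG\times M)$ by the universal $z$-connection and by $\VV$. This gives an algebra $\mathcal B$ in $\QCoh(\cH)\otimes\sD(C)$. In the same way $\cO(\LG)$ gives an algebra $\mathcal B'$ over the fiber $\mathcal B_{x_0}$. Let $\int_C$ be the left adjoint of pullback on commutative algebras. Then
\begin{equation}\label{eq:proj}
\Big(\int_C\mathcal B\Big)\otimes_{\mathcal B_{x_0}}\mathcal B'
\end{equation}
classifies horizontal sections of the bundle with fiber $\op{Spec}\cO(\LG/U)$, together with a lift to $\LG$ at $x_0$. Such a section lies in the open subset $\LG/U$ at $x_0$. It then lies there everywhere: the complement is cut out by a finite dimensional subrepresentation, and horizontal sections vanish nowhere or everywhere. So \eqref{eq:proj} is $\Pi$.

For a map of finite pointed sets $I_+\to J_+$, restrict $\mathcal B^{\boxtimes I}\boxtimes\mathcal B'$ to $C^J\times\{x_0\}$ and apply $p_*$. The colimit of these objects over the twisted arrow category is \eqref{eq:proj}. Indeed, both constructions commute with sifted colimits in the algebra $\mathcal B$ and the module $\mathcal B'$. For $\mathcal B=\Sym F$ and the free module on $F'$, both give $\Sym(p_*F)\otimes F'$.

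The terms of this diagram are sums of Hecke objects. Its maps come from morphisms of representations, fusion, the tensor structure of $\VV$, and counits of adjunction. So Proposition~\ref{prop:hecke}(b) applies. \epf

\begin{lem}\label{lem:free}
Each cohomology group of $R\Gamma(S_\lambda,s^*\cA)$ is a filtered colimit of finite free $\CC[z]$-modules along split injections.
\end{lem}
\pf Compute the colimit in Lemma~\ref{lem:S}(b) by its bar construction. Keeping finitely many simplices and finite dimensional subrepresentations writes $\Pi$ as a filtered colimit of perfect complexes $\Pi_i$. Each $\Pi_i$ has a finite skeletal filtration, whose $k$-th piece is a finite sum of Hecke objects shifted by $[k]$. The transition maps respect these filtrations. We have
\[
R\Gamma(S_\lambda,s^*\cA)=R\Gamma(\cH,\Pi\otimes\cA)=\varinjlim c(\Pi_i\star\cW).
\]

On any quasi-compact open set, $\cW$ has a finite weight filtration by pure complexes \cite{tubach}. Given finitely many indices $i$, choose one such filtration on a sufficiently large open set and combine it with the skeletal filtrations. Then Lemma~\ref{lem:weights} applies on $X_0$ to the objects $\Pi_i\star\cW$ and to the maps between them.

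Let $N_i^b$ be the image of $H^b(\Pi_i\star\cW)$ in $H^b(\Pi\star\cW)$, on $X_0$. By noetherianity it equals the image in $H^b(\Pi_j\star\cW)$ for all large $j$. So $N_i^b$ and the quotients $N_j^b/N_i^b$ are of Hodge type. Moreover $(N_i^b)_i$ and $(H^b(\Pi_i\star\cW))_i$ are isomorphic as ind-objects.

At $z=1$, all points of $S_\lambda$ have the same semisimplification. By (L3), the modules $(N_i^b)_1$ have nilpotent singular support. Consider the colimit of the spectral sequences
\[
H^a\big(c(H^b(\Pi_i\star\cW))\big)\ \Longrightarrow\ H^{a+b}\big(c(\Pi_i\star\cW)\big).
\]
By Corollary~\ref{cor:W} they are confined to $0\le a\le d$, and in the colimit only $a=d$ survives. So the cohomology in degree $b+d$ is $\varinjlim H^d(c(N_i^b))$. By the same corollary these modules are finite free, and the transition maps are injective with free cokernel. \epf

\begin{lem}\label{lem:test}
$s^*\cQ=0$.
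\end{lem}
\pf First let $\lambda=0$. By (Q1) and Lemma~\ref{lem:free}, $s^*\cA$ is a free $\CC[z]$-module of rank one in cohomological degree zero. It is a $\CC[z]$-algebra, so its unit generates it. Hence $s^*\cQ=0$.

For general $\lambda$, the cohomology of $s^*\cA$ has no $z$-torsion, and it agrees with that of $\cO_{S_\lambda}$ after inverting $z$. So it has no negative $\lambda$-weights, and neither does $s^*\cQ$. The restriction of $s^*\cQ$ to the fixed locus $\op{Spec}\CC[z]$ vanishes by the first case. Nakayama's lemma for the $\lambda$-grading gives $s^*\cQ=0$. \epf

\subsection{Proof of the duality}

By (Q1) it suffices to show that $\cQ_0=0$. Suppose not. Let $\varpi:\LHiggs\to\mathbb P^e$ be the equivariant map given by \ref{p:moduli}. Choose a perfect complex $E$ with $F=\varpi_*(E\otimes\cQ_0)\ne0$.

We claim that $F$ has a nonzero fiber at a $\Gm$-fixed closed point $m$. Order the homogeneous coordinates $u_0,\dots,u_e$ by increasing $z$-degree. Let $j$ be maximal such that the restriction of $F$ to $u_0=\dots=u_{j-1}=0$ is nonzero. Then $u_j$ acts invertibly on this restriction. So it is a complex of modules over the polynomial ring in the variables $u_i/u_j$, $i>j$, which have non-negative degrees. By (Q2) and Nakayama, it stays nonzero when the variables of positive degree are set to zero. We are left with a nonzero complex on a fixed affine space. Its cohomology has finite dimensional graded pieces, so it is supported at closed points. This proves the claim.

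Hence $\cQ_0$ has a nonzero fiber at some point, possibly not closed, of $\varpi^{-1}(m)$. This stack contains finitely many polystable Higgs bundles $y$, and all of them are fixed by $\Gm$. By the Hilbert--Mumford criterion, each of its $\CC$-points degenerates to one of them along a cocharacter $\lambda$ of $\op{Aut}(y)$. Such a point has a reduction to $P$ whose Levi quotient is the $M$-reduction of $y$. So it lies in the image of $S_\lambda$.

Up to conjugacy there are countably many pairs $(y,\lambda)$. Since $\CC$ is uncountable, countably many constructible sets which cover the $\CC$-points cover all points. By Lemma~\ref{lem:test}, all fibers of $\cQ_0$ on $\varpi^{-1}(m)$ vanish. This is a contradiction.

So $\Phi$ is fully faithful. The other assertions of Theorem~\ref{thm:B} follow from Theorem~\ref{thm:A} and (L2). \epf

\section{The classical limit}\label{s:limit}

This section proves Theorem~\ref{thm:C}. From now on we forget the gradings at $z=0$. Restrictions from $\cH$ generate $\Perf(\LHiggs)$. So Theorem~\ref{thm:B} shows that $\Phi_0(E)=E\star\cW_0$ is fully faithful. It is compatible with the Hecke functors by construction.

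\subsection{Supports over the Hitchin base}\label{ss:support}

Let $F$ be coherent on $\Higgs$. We describe the support of $\ul{V'}\star F$ in $\Higgs\times T^*C$; compare \cite{ny}.

The characteristic variety of the Hecke kernel lies in the conormal bundles of the strata of modifications of type $\mu$, where $\mu$ is a weight of $V'$. Let $\varphi,\varphi'$ be Higgs fields on the two bundles and let $\xi\in T_x^*C$. The covectors $\varphi$ and $(\varphi',\xi)$ agree on such a stratum exactly when $\varphi=\varphi'$ away from $x$ and $\xi=\op{Res}_x\langle\varphi,d\gamma\,\gamma^{-1}\rangle$, where $\gamma$ is the modification. In trivializations with $\gamma=t^\mu$, the value $\varphi(x)$ lies in the parabolic subalgebra defined by $\mu$, and $\xi=\langle\varphi(x),\mu\rangle$. We draw three conclusions.
\begin{itemize}
\item[(S1)] Hecke functors do not enlarge the image of the support in $B$.
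\item[(S2)] On the support of $\ul{V'}\star F$, the covector $\xi$ is an eigenvalue of $h(\varphi)(x)$ in $V'$.
\item[(S3)] Suppose the cameral cover is unramified at a point $\tilde x$ over $x$. Then the modifications that occur are the translations $\mathsf{Trans}^{\mu,\tilde x}$ of \cite{dp}, and $\xi=\mu(\tilde x)$ on the one indexed by $\mu$.
\end{itemize}

Functions on $B$ act on $\cW_0=\Phi_0(\cO)$. By full faithfulness this defines a map $h':\LHiggs\to B$. We claim that $h'={}^Lh$.

Let $y$ be a point with $b={}^Lh(y)\notin\Delta$, and put $a=h'(y)$. By (S2), the characteristic polynomial of $h'$ in $V'$, evaluated on the Higgs field at $x$, acts nilpotently on
\[
\Hom_{X_0}\big(\cW_0,\op{End}(\ul{V'}_x)\star\cW_0\big)=R\Gamma\big(\LHiggs,\op{End}(\ul{V'}_x)\big).
\]
Apply this to the identity endomorphism. It follows that every eigenvalue of $b$ in $V'$ is an eigenvalue of $a$ in $V'$.

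View $a$ and $b$ as ${}^L\mathfrak t$-valued forms on a common connected cover of $C$. Let $\Lambda$ be the character lattice of the torus of $\LG$, and $W$ the Weyl group. The map $\mu\mapsto\mu(b)$ is injective on $\Lambda$, because $b\notin\Delta$. Comparing ranks gives an injective endomorphism $u$ of $\Lambda$ with $\mu(b)=(u\mu)(a)$, and $u\mu$ lies in the convex hull of $W\mu$. Thus $u$ does not increase lengths and has nonzero integer determinant, so it is an isometry. Then $u\mu\in W\mu$ for all $\mu$, and therefore $u\in W$. Hence $a=b$ in $B$. Such points $y$ are dense in the reduced stack $\LHiggs$, which proves the claim.

Perfect complexes supported over a closed subset of $B$ are generated by tensor products with the Koszul complex of its equations. So the claim and (S1) complete the proof of part {\bf (1)}.

\subsection{Equivalence over the elliptic locus}

By part {\bf (1)}, $\Phi_0$ and its right adjoint localize over $B$. So we may work over an affine open subset $B'\subset B^{\rm ell}$. There both stacks are smooth Deligne--Mumford stacks with trivial canonical bundle, and their moduli spaces are projective over $B'$. The loci removed in section~\ref{ss:proofW} consist of unstable Higgs bundles, so $\cW_0=\sigma_*\cO$ over $B'$. The formula of Proposition~\ref{prop:W} localizes over $B$. Hence $\Phi_0$ stays fully faithful.

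Let $F$ be coherent, and let $E$ be one of the generators in Lemma~\ref{lem:tannaka}. Then $\Hom(\Phi_0E,F)=\Hom(\sigma_*\cO,E^\vee\star F)$ is a bounded coherent complex over $B'$. By the criterion for coherence in \cite{bnp}, the right adjoint of $\Phi_0$ preserves bounded coherent complexes. By Grothendieck duality over $B'$, the left and right orthogonals of the image coincide. So the image is a direct factor.

The target splits into blocks indexed by a connected component, that is, an element of $\pi_1(G)$, and a character of the generic stabilizer $Z(G)$; see \cite[Sections~4 and~5]{dp}. Each block is indecomposable. Indeed, a central idempotent equals $0$ or $1$ at the generic point, hence on all vector bundles, and these generate. The $Z(G)$-isotypic parts of the objects $\ul{V'}_{x_0}\star\sigma_*\cO$ are nonzero and meet every block. This proves part {\bf (2)}.

\subsection{The smooth fibers}

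Fix $b\notin\Delta$. For all but countably many points $\tilde x$ of the cameral cover, the cover is unramified at $\tilde x$ and $\mu\mapsto\mu(\tilde x)$ is injective on $\Lambda$. On the fiber ${}^Lh^{-1}(b)$, the $\mu(\tilde x)$-eigenspace of the Higgs field on $\ul{V'}_x$ is then a sum of copies of the line bundle $\mathfrak L^{\mu,\tilde x}$ of \cite{dp}.

By (S3), if $\Phi_0(E)$ is supported at $p$, then $\Phi_0(\mathfrak L^{\mu,\tilde x}\otimes E)$ is supported at $\mathsf{Trans}^{\mu,\tilde x}(p)$. The structure sheaf of the fiber goes to a complex supported at the origin $\sigma(b)$. The duality of \cite{dp} obeys the same two rules: it sends the origin to the trivial line bundle, and $\mathsf{Trans}^{\mu,\tilde x}$ to tensoring with $\mathfrak L^{\mu,\tilde x}$. The allowed points $\tilde x$ generate the Picard group of the cameral cover, so these translations act transitively on $h^{-1}(b)$. This proves part {\bf (3)}. \epf

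\section{The microlocal structure of the Whittaker sheaf}\label{s:whittaker}

This section proves Proposition~\ref{prop:W}. The method is the weight estimate in the quantization theorems of Teleman \cite{teleman} and Halpern-Leistner \cite{hl}. The bounds we prove for Hodge modules are of the kind that P\u{a}durariu and Toda \cite{pt} use to define limit categories. In this section ``weight'' refers to an action of $\Gm$.

\subsection{Weights of Dolbeault complexes}

Let $\Gm$ act on a smooth variety $Y$. A function has weight $a$ if $f(ty)=t^af(y)$. At a fixed point $p$, let $n_+$ and $n_-$ be the sums of the positive and of the negative weights of $T_p^*Y$. Let $Y^+$ be the set of points having a limit as $t\to0$. The weights of a perfect complex at $p$ are those of its derived fiber.

\begin{lem}\label{lem:BB}
Let $Y$ be projective over an affine $\Gm$-variety, and let $\cE$ be an equivariant perfect complex on $Y$. If the weights of $\cE$ are $\ge n_-$ at every fixed point, then the weights of $R\Gamma_{Y^+}(Y,\cE)$ are $\ge0$. The converse holds if $Y$ is affine. The same is true with strict inequalities.

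Consequently each of the bounds $\ge n_-$, $>n_-$, $\le n_+$, $<n_+$ is preserved by direct image under a projective equivariant map to a smooth affine variety.
\end{lem}
\pf The closed set $Y^+$ is filtered by Bia\l ynicki-Birula cells. The contribution of a cell with normal bundle $\mathcal N$ is filtered by the cohomology of $\cE\otimes\Sym^j\mathcal N\otimes\det\mathcal N$ on the cell. The weights of $\mathcal N$ are positive with sum $-n_-$, and functions along the fibers of the cell have non-negative weights. This gives the first assertion.

If $Y$ is affine, the cells are closed and disjoint. The lowest weight part of a contribution is then the complex of sections of the lowest weight part of $\cE\otimes\det\mathcal N$ on the fixed component. It is nonzero, which gives the converse.

Under a proper map, the preimage of the attracting set is the attracting set. This proves the last assertion for the lower bounds. Inverting the action gives the upper bounds. \epf

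Let $Y$ be affine, let $Y/\Gm\to\Bun$ be smooth, and let $N$ be coherent. Write $\Dol(N)$ for the Higgs complex $N_0\otimes\Omega_Y^\bullet$ of the pullback of $N_0$. Up to shift it is the restriction of $N_0\otimes\omega_Y$ to the zero section of $T^*Y$. Since $N_0$ is graded, the weights of $N_0\otimes\omega_Y$ at any fixed covector over $p$ occur among the weights of $\Dol(N)$ at $p$.

\begin{lem}\label{lem:window}
{\bf (a)} If $N$ is of Hodge type or lies in $\cC$, the weights of $\Dol(N)$ lie in $[n_-,n_+]$.

{\bf (b)} If $N$ comes from a complex of mixed Hodge modules which is extended by zero from $Y-Y^+$, the weights are $<n_+$.
\end{lem}
\pf We use induction on supports and equivariant resolution of singularities. They reduce the case of Hodge modules to objects $f_*k_*\VV$. Here $f:Y'\to Y$ is projective and equivariant, $Y'$ is smooth, $k$ is the inclusion of the complement of an invariant normal crossing divisor $D$, and $\VV$ is an equivariant polarizable variation. By \cite[3.11]{saito2},
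\[
\Dol(f_*k_*\VV)=f_*\big(\op{gr}\mathcal V\otimes\Omega_{Y'}^\bullet(\log D)\big)
\]
up to shift, where $\mathcal V$ is Deligne's extension with residues in $[0,1)$.

At a fixed point of $Y'$ choose homogeneous coordinates, of weights $w_j$, in which $D$ is a union of coordinate hyperplanes. The action on $\mathcal V$ is given by the connection. So every weight of the logarithmic complex has the form
\begin{equation}\label{eq:log}
\textstyle\sum_j\varepsilon_jw_j,\qquad\varepsilon_j\in[0,1)\text{ for the equations of }D,\quad\varepsilon_j\in\{0,1\}\text{ otherwise}.
\end{equation}
This lies in $[n_-,n_+]$, and Lemma~\ref{lem:BB} proves (a) for complexes of Hodge type.

By Lemma~\ref{lem:tannaka}, objects of $\cC$ are locally built from direct images along $C^m$ of pure complexes tensored with line bundles on $C^m$. Apply the case just proved to $Y\times C^m$, locally on $C^m$. It bounds the weights of the restriction to the fixed locus of the cotangent bundle. These bounds survive the twist and the direct image. This completes (a).

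For (b), the dual of $N$ is a $*$-extension from $Y-Y^+$. It is built from objects $f_*k_*\VV$ with $(Y')^+\subset D$. At each fixed point some equation of $D$ then has negative weight. So \eqref{eq:log} is $>n_-$. Duality replaces a weight $a$ by $n_++n_--a$, which gives (b). \epf

\subsection{Removing unstable strata}

Let $\nu$ be dominant. Let $P\subset G$ be a proper standard parabolic subgroup whose Levi subgroup $M$ centralizes $\nu$. Let $\fS_{\nu,P}$ be the stack of $P$-bundles whose $M$-bundle has Harder--Narasimhan type $\mu\le\theta+\nu$, in the order defined by the coroots of $M$. For a simple root $\alpha_i$ outside $M$ we have
\begin{equation}\label{eq:slope}
\langle\alpha_i,\mu\rangle\ge2g-2+\langle\alpha_i,\nu\rangle>0.
\end{equation}
So the reduction to $P$ is a coarsening of the Harder--Narasimhan reduction, and $\fS_{\nu,P}$ is a smooth closed substack of $X_\nu$ \cite[Section~7]{dg}. Let $\widetilde\fS_{\nu,P}\subset T^*X_\nu$ be the closed set of Higgs bundles over $\fS_{\nu,P}$ whose Higgs field preserves the reduction.

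\begin{lem}\label{lem:strata}
If $N$ is of Hodge type on $X_\nu$ or lies in $\cC$, then $\Hom\big(\cW_0,\,R\Gamma_{\widetilde\fS_{\nu,P}}N_0\big)=0$ on $T^*X_\nu$.
\end{lem}
\pf Write $\fS=\fS_{\nu,P}$, and choose a central cocharacter $\lambda$ of $M$ that defines $P$.

{\bf Charts.} Let $E\in\fS$ be induced from an $M$-bundle, so that $\lambda$ acts on $E$. By \cite[Theorem~1.1]{ahr} there is a smooth map $Y/\Gm\to X_\nu$, with $Y$ affine, and a fixed point over $E$ with tangent space $H^1(C,\mathfrak g_E)$. The preimage of $\fS$ is smooth and invariant, with tangent space $H^1(C,\mathfrak p_E)$. This is also the tangent space of $Y^+$. After shrinking $Y$, we may assume that the fixed locus is connected and that the preimage of $\fS$ is $Y^+$. Every point of $\fS$ specializes to a bundle induced from $M$. So a finite disjoint union of such charts, again denoted $Y$, covers a neighborhood of $\fS$.

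Let $Y_q$ be the $(q+1)$-fold fiber product of $Y$ over $X_\nu$. It is smooth and affine, and we let $\Gm$ act diagonally. The preimage of $\fS$ in it is $Y_q^+$. Indeed, a point of $Y^+$ gives a map $\mathbb A^1/\Gm\to X_\nu$, which is the degeneration of a $P$-reduction to its Levi quotient. That reduction is unique, so isomorphisms between such points extend over the degenerations. A Higgs field extends over the degeneration exactly when it preserves the reduction. Hence the preimage of $\widetilde\fS_{\nu,P}$ is the intersection of $(T^*Y_q)^+$ with the closed subset $Y_q\times_{X_\nu}T^*X_\nu$, on which the pullbacks of $\cW_0$ and $N_0$ are supported.

{\bf The bound for $\cW$.} On each $Y_q$, the weights of $\Dol(\cW)$ are $<n_+$. If $\nu\ne0$, then $\fS$ does not meet $X_0$, and this is Lemma~\ref{lem:window}(b).

If $\nu=0$, then $\cW=i_*k_*\mathcal R$, and the preimage of $\Sigma$ lies in $Y_q^+$. Take a simple root $\alpha_i$ outside $M$. The $i$-th coordinate of $\mathbb A^\ell$ defines a boundary divisor of $\Sigma^\circ$. Since $\langle\alpha_i,\lambda\rangle\ne0$, this divisor passes through every fixed point over $\Sigma$, and its equation has nonzero weight. The weight is positive because we are inside $Y_q^+$. So \eqref{eq:log} is $<n_+$, and Lemma~\ref{lem:BB} applies to $i$.

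{\bf Conclusion.} By Lemma~\ref{lem:window}(a), the weights of $\cW_0^\vee\otimes N_0$ at the fixed points of $T^*Y_q$ are greater than $n_--n_+$. This number is the sum of the negative cotangent weights of $T^*Y_q$. By Lemma~\ref{lem:BB}, the complex
\[
\Hom_{T^*Y_q}\big(\cW_0,\,R\Gamma_{(T^*Y_q)^+}N_0\big)
\]
has only positive weights. The corresponding complex for $Y_q/\Gm^{q+1}$ is built from shifted copies of its invariants, so it vanishes. These stacks form the \v Cech nerve of $Y/\Gm\to X_\nu$. The lemma follows by descent. \epf

\subsection{Morphisms out of the Whittaker sheaf}\label{ss:proofW}

We now prove Proposition~\ref{prop:W}.

For a dominant $\mu$ there is a least dominant $\nu$ with $\mu\le\theta+\nu$. The difference $\theta+\nu-\mu$ is a combination of coroots of the centralizer of $\nu$. This is the Langlands retraction; see \cite[Appendix~B]{dg}. So $\Bun-X_0$ is stratified by the stacks $\fS_{\nu,P}$ with $\nu\ne0$ and $M$ the full centralizer of $\nu$. On such a stratum \eqref{eq:slope} shows that all slopes of $(\mathfrak g/\mathfrak p)_E\otimes K$ are negative. Hence every Higgs field preserves the reduction.

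Let $N\in\cC$. Remove the strata one at a time. Lemma~\ref{lem:strata} shows that the restriction $\Hom_{X_\nu}(\cW,N)\to c(N)$ is an isomorphism at $z=0$. It is an isomorphism at $z=1$ because $\cW_1$ is extended by zero. So it is an isomorphism. Passing to the limit over $\nu$ proves the first assertion.

On $X_0$, identify $\mathfrak g^*$ with $\mathfrak g$. The sheaf $\cW_0$ is obtained from $T^*(\mathbb A^\ell/T)$ by pullback and direct image. The correspondence consists of pairs $(E,\varphi)$ with $E\in\Sigma$ and $\varphi$ taking values in $\mathfrak p_0+\sum_i\mathfrak g_{-\alpha_i}$. The components $\xi_i\in\CC$ of $\varphi$ along $\mathfrak g_{-\alpha_i}$ are the cotangent coordinates on $\mathbb A^\ell$.

We have $\xi_i=0$ exactly when $(E,\varphi)\in\widetilde\fS_{0,P_i}$, where $P_i$ is the $i$-th maximal parabolic subgroup. Every intersection of these closed sets has the form $\widetilde\fS_{0,P}$. By Lemma~\ref{lem:strata} and Mayer--Vietoris, we may remove all of them without changing $c(N)_0$.

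Where all $\xi_i$ are nonzero, $T^*(\mathbb A^\ell/T)$ is the single point $BZ(G)$. There $\op{gr}k_*\mathcal R$ is the regular representation. The pairs above this point are the sections of the twisted form of $(f+\mathfrak p_0)/U_0$, where $f$ is a principal nilpotent element and $U_0$ is the unipotent radical of $P_0$. By Kostant's theorem they form the Hitchin section. So on the remaining open set $\cW_0=\sigma_*\cO_B$, up to a shift of $z$-degree on each isotypic part. There $\sigma$ is finite, unramified and of codimension $d$, with image in the smooth locus. Hence
\[
c(N)_0=R\Gamma(B,\sigma^!N_0)\cong R\Gamma(B,\sigma^*N_0)[-d].
\]
This proves Proposition~\ref{prop:W}. \epf

\appendix

\section{Hecke functors for Rees modules}

The construction follows the usual one for $\mathcal D$-modules. The input from Hodge theory is that the kernels stay in an abelian category under all the operations. The Satake equivalence for Hodge modules, and its associated graded, are discussed in \cite{fedorov}.

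\subsection{The sheaf theory}

Let $X_{\rm Hod}$ be the Hodge prestack of $X$, the deformation of $X\to X_{\rm dR}$ to the normal bundle \cite{simpson3}, \cite[II.9]{gr}. For smooth $X$, the graded ind-coherent sheaves on $X_{\rm Hod}$ form the category $\sD(X)$. We take this as the definition of $\sD(X)$ in general. The construction $X\mapsto X_{\rm Hod}$ preserves fiber products. So \cite[II.3]{gr} supplies external products, pullbacks $f^!$, and left adjoints $f_*$ for ind-proper $f$, with coherent base change. The theory $\sM$ is a fiber product of sheaf theories, so it has the same operations.

We apply this only to formally smooth ind-stacks. On these, $\sD(X)$ has a t-structure, and the torsion-free objects of its heart are filtered $\mathcal D$-modules as in \cite[7.11]{bd}. Saito's filtered modules on a singular variety do not depend on the smooth embedding \cite[2.1.20, 3.2.6]{saito1}. Hence a Hodge module on a closed algebraic substack of $X$ defines an object of the heart. On such objects $f_*$ is Saito's filtered direct image, since both are computed by embedding in a relative projective space.

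\subsection{The Hecke action}

\begin{prop}\label{prop:hecke}
The category $\cT$ acts on $\sD(\Bun)$, with the following properties.
\begin{itemize}
\item[{\bf (a)}] At $z=1$ this is the usual Hecke action. At $z=0$ its kernels are the associated graded sheaves of the intersection cohomology Hodge modules.
\item[{\bf (b)}] The functors attached to $S\to C^I$ and $V'\in\Rep((\LG)^I)$ lift to $\sM$, coherently in $S$, $I$ and $V'$. They send a pure complex on $\Bun$ to a pure complex of the same weight on $\Bun\times S$. Hence Hecke objects act on $\sM(\Bun)$ and preserve pure complexes and their weights.
\item[{\bf (c)}] $R\Gamma(C,\ul{V'}\otimes L)\star N$ is the $\cO$-module direct image of $(\ul{V'}\star N)\otimes L$ along $C$. It is coherent if $N$ is coherent.
\item[{\bf (d)}] The value of any of these functors on a quasi-compact open set depends only on the restriction of $N$ to a larger quasi-compact open set.
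\end{itemize}
\end{prop}
\pf The Hecke stack $\mathbf{Hk}_S$ is a formally smooth, ind-proper groupoid over $\Bun\times S$. So $\sM(\mathbf{Hk}_S)$ is monoidal under convolution and acts on $\sM(\Bun\times S)$. The same holds for $\sD$.

Geometric Satake attaches to $V'$ a shifted perverse sheaf on $\mathbf{Hk}_S$. It is a sum of intersection cohomology sheaves. We give these their Hodge structures, twisted to have weight zero. The multiplicity spaces for convolution and fusion are spanned by classes of algebraic cycles. Therefore all morphisms of the Satake category, and all its structure isomorphisms, are morphisms of Hodge modules.

These sheaves are universally locally acyclic over $S$. So pullback in $S$ and fiber products over $S$ are non-characteristic, and commute with the Rees construction \cite[2.25]{saito2}. Proper direct images commute with it by Saito's strictness theorem. Thus the Rees modules of the kernels are stable under convolution, under pullback in $S$, and under direct image along the closed embeddings attached to maps of finite sets.

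The kernels lie in one shift of the heart, so their mapping spaces are discrete. The classical associativity and fusion constraints therefore determine all higher coherences. We obtain monoidal functors from $\Rep((\LG)^I)$ to the $\sD(C^I)$-linear endofunctors of $\sD(\Bun\times C^I)$, compatibly in $I$, and the same for $\sM$. Such a system for $\sD$ is an action of $\cT$; see \cite[Sections~8 and~11]{agkrrv}. This gives (a).

The twisted product of $N$ with a kernel is locally an external product. So it is pure when $N$ is pure, and Saito's direct image theorem gives (b).

The formula in (c) holds by the definition of the action. Up to shifts, the same object is the de Rham direct image of the one-point Hecke functor applied to $N\boxtimes N'$, where $N'$ is the Rees module on $C$ induced from a line bundle. The one-point kernel is locally constant over $\Bun\times C$ and has proper support. So all these operations preserve coherence. Finally, (d) holds because the support of each kernel is of finite type over $\Bun\times S$. \epf

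\end{document}
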